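\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{conc}{Conclusion}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{claim}[prop]{Claim}
\newtheorem{fact}[prop]{Fact}
\theoremstyle{remark}
\newtheorem*{problem}{Problem}
\DeclareMathOperator{\bad}{Bad}
\newcommand{\X}{\mathcal{X}}
\newcommand{\restr}{{\upharpoonright}}
\newcommand{\subs}{\subseteq}
\newcommand{\cat}{{}^\frown}
\numberwithin{equation}{section}

\begin{document}
\title{Gently coloring Aronszajn trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Continuum Hypothesis is consistent with the Coloring
Axiom for Trees and with the statement that every Aronszajn line
contains a Countryman line. This answers three questions of Krueger and
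Martinez Mendoza. No large cardinals are used, and $2^{\aleph_1}$ may be
as large as desired.
\end{abstract}
\maketitle

\section{Introduction and Notation}

Problem 4 of Krueger and Martinez Mendoza \cite{KM} asks whether CH is
consistent with the assertion that every Aronszajn line contains a
Countryman line. Problems 2 and 3 of the same paper ask whether CH is
consistent with the Coloring Axiom for Trees (CAT), first for one
Aronszajn tree and then for all of them.

The answer to all three is yes. Over any model of CH, we force both
statements without adding reals, collapsing cardinals, or changing
$2^{\aleph_1}$.

An \emph{Aronszajn line} is an uncountable linear order that contains no
copy of $\omega_1$, of $\omega_1^*$, or of an uncountable set of reals.
A \emph{Countryman line} is an uncountable linear order whose square is
a union of countably many chains. Countryman lines are Aronszajn. Shelah
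\cite{Sh76} constructed one in ZFC, and conjectured that consistently
every Aronszajn line contains one. An Aronszajn tree $T$ satisfies CAT
if for every $K\subs T$ there is an uncountable antichain whose pairwise
meets lie all in $K$ or all outside $K$. Under PFA, Shelah's conjecture
is equivalent to CAT \cite{AS,To}, and Moore \cite{Mo} proved that PFA
implies both. K\"onig, Larson, Moore and Veli\v{c}kovi\'c \cite{KLMV}
then greatly reduced the large cardinals required.

All of these models satisfy $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$. Parts
of the theory were known to survive under CH. Abraham and Shelah
\cite{AS} obtained a model of CH in which any two Aronszajn trees have
club-isomorphic subtrees. The closest work to ours is \cite{KM}, which
proves consistency results with CH for Countryman lines and coherent
trees; for example, the filter $\mathcal U(T)$ can be an ultrafilter for
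every non-Suslin coherent tree $T$. There is a limit to what can
survive. By a theorem of Sierpi\'nski, under CH the uncountable sets of
reals have no finite basis, so Moore's five element basis cannot be
recovered in full.

What we actually force is a single partition property of trees, the
principle $(\star)$ below. It implies CAT, and it implies that any two
Aronszajn lines have uncountable suborders that are isomorphic or
anti-isomorphic.

The method is that of Eisworth, Nyikos and Shelah \cite{ENS}. They
destroy all S--spaces of a certain kind in one step by forcing over a
\emph{maximal safe family}. The members of the family are treated
directly. A space outside the family forms a dangerous product with
finitely many members, and treating those members destroys it
indirectly. We use this device for colorings of trees, where its output
is exactly what is needed to make a second forcing proper. Promises, and
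the trick of turning a set of bad tuples into a promise, go back to
Shelah \cite[Chapter V]{pif}; see also \cite{AS,AT}. The notion of a
model accepting a tuple, and the idea of playing one color against the
other in Theorem \ref{witthm}, are adapted from \cite{Mo}. Our version
of acceptance needs neither the Mapping Reflection Principle nor
saturation of Aronszajn trees.

We assume familiarity with proper forcing. A \emph{tree} will be an
uncountable set $T$ of countable sequences of hereditarily finite sets,
closed under initial segments, in which every level $T_\alpha$ is
countable. Every Aronszajn tree in which meets exist is isomorphic to
one of these. A \emph{subtree} is a subset that is itself a tree, so
\emph{subtrees are always uncountable}. A tree is \emph{pruned} if each
node extends to every higher level. Every tree has a pruned subtree,
namely the set of nodes with uncountably many extensions. We write $|t|$
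for the length of $t$, and $T[s]$ for the set of nodes comparable with
$s$.

The product $T^0\otimes\dots\otimes T^{n-1}$ consists of the tuples of
nodes of equal length. We regard it as a tree by reading a tuple of
sequences as a sequence of tuples. A \emph{projection} is a map between
trees that preserves lengths and initial segments. The image of a tree
$Z$ under a projection is a tree, and the preimage of any subtree of
that image is a subtree of $Z$.

\begin{defn}
A relation $E$ on a tree $T$ is \emph{open} if it is symmetric, relates
only incomparable nodes, and $s\,E\,t$ implies $s'\,E\,t'$ whenever
$s\subs s'$ and $t\subs t'$. We then call $(T,E)$ a \emph{graph}. A
\emph{clique} is a set of pairwise related nodes. We say $E$ is
\emph{dense} if for any two subtrees $Z,Z'$ there are $s\in Z$ and
$t\in Z'$ with $s\,E\,t$. In a product of graphs, two tuples are related
if they are related in every coordinate.
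\end{defn}

Our principle reads as follows.
\begin{itemize}
\item[$(\star)$] If $E$ and $E'$ are disjoint open relations on a tree
and $E\cup E'$ is dense, then $E$ or $E'$ has an uncountable clique.
\end{itemize}

\begin{lem}\label{denselem}
\hfill
\begin{enumerate}
\item Incomparability is dense on every Aronszajn tree.
\item Let $D$ be a dense open relation on $T$, and let $\pi,\pi'$ be
projections from pruned trees $Z,Z'$ into $T$. Then any $z\in Z$ and
$z'\in Z'$ have extensions whose images are $D$--related.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), the first subtree has two nodes on some level, and any node of
the second subtree on that level differs from one of them. For (2),
apply density to the images of $Z[z]$ and $Z'[z']$, and use openness.
\end{proof}

By a \emph{model} we mean a countable elementary submodel $N$ of a large
$H(\lambda)$ that contains the fixed objects under discussion. We put
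$\delta_N=N\cap\omega_1$.

\begin{defn}\label{forcingdef}
Let $P$ be a notion of forcing.
\begin{enumerate}
\item A decreasing sequence in $N\cap P$ is \emph{$(N,P)$--generic} if
it meets every dense open set in $N$. We say $P$ is \emph{totally
proper} if, for every model $N$, each $p\in N\cap P$ begins such a
sequence with a lower bound. Such a $P$ is proper and adds no reals.
\item $P$ has the \emph{$\aleph_2$--p.i.c.} if the following holds.
Suppose $i<j<\omega_2$, that $N_i\ni i$ and $N_j\ni j$ are models with
$N_i\cap\omega_2\subs j$ and $N_i\cap i=N_j\cap j$, and that
$h:N_i\to N_j$ is an isomorphism that fixes $N_i\cap N_j$ pointwise and
sends $i$ to $j$. Then each $p\in N_i\cap P$ has an $(N_i,P)$--generic
extension forcing that $r\in\dot G\Leftrightarrow h(r)\in\dot G$ for all
$r\in N_i\cap P$.
\item A \emph{tower} is a continuous chain of models
$\langle N_i:i\le\alpha\rangle$, where $\alpha<\omega_1$, with
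$\langle N_j:j\le i\rangle\in N_{i+1}$ for $i<\alpha$. We say $P$ is
\emph{weakly $<\omega_1$--proper} if, for every tower, each
$p\in N_0\cap P$ has an extension forcing that
$\{i\le\alpha:\dot G\cap N_i\text{ is generic over }N_i\}$ has order
type $\alpha+1$.
\item Let $P$ be totally proper. A $P$--name $\dot Q$ for a forcing is
\emph{complete for $P$} if the following holds. Suppose $N_0\in N_1$ are
models, $\bar G\in N_1$ is a filter on $N_0\cap P$ that is generic over
$N_0$ and has a lower bound, and $\dot q\in N_0$ names a condition of
$\dot Q$. Then there are names $\dot q_n\in N_0$, with
$\dot q_0=\dot q$, such that every $(N_1,P)$--generic lower bound of
$\bar G$ forces that $\langle\dot q_n:n<\omega\rangle$ is an
$(N_0[\dot G],\dot Q)$--generic sequence with a lower bound.
\end{enumerate}
\end{defn}

Clause (4) implies the property called $2$--completeness in \cite{EN},
where the lower bound may be assumed generic over one further model. We
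quote two iteration theorems. The first extends Shelah's theorem on not
adding reals; see also \cite{ALM}.

\begin{fact}[Eisworth and Nyikos \cite{EN}]\label{nnr}
Let $\langle P_\alpha,\dot Q_\alpha:\alpha<\epsilon\rangle$ be a
countable support iteration. Suppose each $\dot Q_\alpha$ is forced to
be totally proper and weakly $<\omega_1$--proper, and is complete for
$P_\alpha$. Then $P_\epsilon$ is totally proper.
\end{fact}

\begin{fact}[Shelah {\cite[Chapter VIII, \S2]{pif}}]\label{pic}
Under CH, a countable support iteration of length at most $\omega_2$ of
proper forcings with the $\aleph_2$--p.i.c.\ has the $\aleph_2$--c.c.
\end{fact}

\section{Handling Gentle Families}

In this section we define a forcing $P(\X)$ that adds an uncountable
clique to every member of a family $\X$ of graphs. We show that it can
be iterated without adding reals, provided $\X$ satisfies a
combinatorial condition. The next section supplies families that satisfy
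it.

\begin{defn}
Fix a graph. A subtree is \emph{free} if no two of its nodes are
related, and \emph{safe} if it has no free subtree. A set of nodes
closed under initial segments is \emph{null} if it contains no safe
subtree.
\end{defn}

Subtrees of safe trees are safe, and countable sets are null. By
openness, the downward closure of an uncountable set of pairwise
unrelated nodes is a free subtree.

Let $\X=\langle(T^\xi,E^\xi):\xi<\kappa\rangle$ be a family of graphs. A
\emph{type} is a nonempty finite sequence $v$ of ordinals below $\kappa$,
with repetitions allowed. We write $(T^v,E^v)$ for the product of the
graphs $(T^{v(i)},E^{v(i)})$. For subsets of $T^v$, the words free, safe
and null refer to $E^v$.

\begin{defn}\label{witdef}
Let $B\subs T^v$ be a safe subtree. A \emph{witness} for $B$ is a
subtree $W$ of a finite power $B^m$, where $m\geq1$, with the following
property. Whenever $w$ is a type and $Z\subs T^w\otimes W$ is a subtree
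whose projection to $T^w$ is not null, there is a $j<m$ such that
\[
Z^{(j)}=\{x\cat y_j:(x,y_0,\dots,y_{m-1})\in Z\}
\]
is not null in $T^{w\cat v}$. The family $\X$ is \emph{gentle} if every
$T^\xi$ is safe and every safe subtree of every $T^v$ has a witness.
\end{defn}

Any subtree of a witness is a witness, so witnesses may be taken to be
pruned. For the rest of this section $\X$ is gentle, and all models
contain $\X$.

A \emph{point} is a pair $(\xi,t)$ consisting of an \emph{index}
$\xi<\kappa$ and a sequence $t$. A \emph{tuple of type $v$} is a tuple
$x=(x_0,\dots,x_{|v|-1})$ of sequences of a common length, which we call
the length of $x$. Its points are the pairs $(v(i),x_i)$. A tuple is
\emph{injective} if its points are distinct, and two tuples are
\emph{disjoint} if they have no point in common. Tuples always come with
a type, which we often leave unnamed, and a point counts as a tuple with
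one entry. We also allow the empty tuple, for which all requirements
below are vacuous.

\begin{defn}
A \emph{promise} is a pair $(v,B)$, where $B$ is a pruned safe subtree
of $T^v$.
\end{defn}

\begin{defn}\label{conddef}
A condition in $P(\X)$ is a quadruple $p=(\alpha_p,u_p,a_p,\Phi_p)$ such
that
\begin{enumerate}
\item $\alpha_p<\omega_1$, and $\Phi_p$ is a countable set of promises;
we let $d_p$ be the set of indices occurring in their types;
\item $u_p$ and $a_p$ are disjoint countable sets of points $(\xi,t)$
with $\xi\in d_p$ and $t\in T^\xi$, and $|t|=\alpha_p$ for the points in
$u_p$;
\item if $(\xi,s)$ and $(\xi,t)$ are distinct members of $u_p\cup a_p$,
then $s\,E^\xi\,t$;
\item for each $(v,B)\in\Phi_p$, the level $B_{\alpha_p}$ contains
infinitely many pairwise disjoint injective tuples whose points lie in
$u_p$.
\end{enumerate}
We put $q\le p$ if
\begin{enumerate}
\setcounter{enumi}{4}
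\item $\alpha_q\ge\alpha_p$, $a_q\supseteq a_p$ and
$\Phi_q\supseteq\Phi_p$;
\item if $(\xi,t)\in u_q$ and $\xi\in d_p$, then
$(\xi,t\restr\alpha_p)\in u_p$.
\end{enumerate}
We say $p$ \emph{carries} a tuple $x$ of length at least $\alpha_p$ if
$x\restr\alpha_p$ is injective and its points lie in $u_p$.
\end{defn}

The set $a_p$ approximates the cliques. The set $u_p$ marks the places
above which they may still grow.

\begin{lem}\label{addpromise}
Let $p$ be a condition and $(v,B)$ a promise. Assume either that $p$
carries some $s\in B_{\alpha_p}$, or that $v=\langle\xi\rangle$ with
$\xi\notin d_p$. Then there are $q\le p$, with $\alpha_q$ arbitrarily
large, such that $(v,B)\in\Phi_q$.
\end{lem}
\begin{proof}
In the second case let $s\in B_{\alpha_p}$ be arbitrary. As $B$ is
pruned and safe, every node of $B$ has two related extensions. Choose
related $y^0,z^0$ above $s$, then related $y^1,z^1$ above $z^0$, and so
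on. The $y^k$ are pairwise related. Extend them within $B$ to a common
level $\beta$, which may be as large as we like.

A finite set of points meets only finitely many members of a pairwise
disjoint family of tuples. So we can recursively choose, for each
$(v',B')\in\Phi_p$, infinitely many members of $B'_{\alpha_p}$ carried
by $p$, in such a way that all chosen tuples are disjoint from one
another and from $s$. Extend each of them to level $\beta$ within its
own $B'$.

Let $u$ be the set of points of these extensions and of the $y^k$. Two
distinct points of $u\cup a_p$ with the same index either extend
distinct points of $u_p\cup a_p$, or occupy the same coordinate of two
different $y^k$. In both cases they are related. Hence
$q=(\beta,u,a_p,\Phi_p\cup\{(v,B)\})$ is as required.
\end{proof}

\begin{prop}\label{cliqueprop}
For every $\beta<\omega_1$, the conditions $q$ with $\alpha_q\ge\beta$
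are dense. For every $\xi<\kappa$, so are the conditions $q$ for which
$a_q$ contains a point $(\xi,t)$ with $|t|\ge\beta$.
\end{prop}
\begin{proof}
If $\Phi_p$ is empty we may simply raise $\alpha_p$. Otherwise we apply
Lemma \ref{addpromise} to a promise in $\Phi_p$. Since $T^\xi$ is safe,
the lemma also lets us put $\xi$ into the support. So $p$ has an
extension $q$ with $\alpha_q\ge\beta$ and $\xi\in d_q$. Now move one
point with index $\xi$ from $u_q$ to $a_q$. This spoils at most one
tuple from each of the families in clause (4).
\end{proof}

\begin{defn}
Let $D\subs P(\X)$ be dense and open, and suppose $p$ carries
$s\in T^v_{\alpha_p}$. We let $\bad(v,s,p,D)$ be the set of $z\in T^v[s]$
such that no $q\le p$ in $D$ with $\alpha_q\le|z|$ carries $z$.
\end{defn}

\begin{prop}\label{badprop}
$\bad(v,s,p,D)$ is null.
\end{prop}
\begin{proof}
The set is closed under initial segments. If it is not null, it contains
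a pruned safe subtree $B$, and $B_{\alpha_p}=\{s\}$. By Lemma
\ref{addpromise} and the density of $D$, some $q\le p$ in $D$ has
$(v,B)\in\Phi_q$. Then $q$ carries a member of $B_{\alpha_q}$, and that
member is not bad.
\end{proof}

\begin{defn}
Let $N$ be a model, and let $x$ be a tuple of length at least $\delta_N$
whose type $w$ lies in $N$. We say $x$ \emph{runs through} a set $Z\in N$
if $x\restr\gamma\in Z$ for all $\gamma<\delta_N$. We say $N$
\emph{accepts} $x$ if $x$ runs through $T^w$ but through no null subset
of $T^w$ that belongs to $N$.
\end{defn}

If some tuple runs through $Z\in N$, then $Z$ is uncountable by
elementarity. The next lemma is where gentleness is used.

\begin{lem}\label{acceptlem}
Suppose $N$ accepts $x$.
\begin{enumerate}
\item If $p\in N$ carries $x$ and $D\in N$ is dense and open, then some
$q\le p$ in $N\cap D$ carries $x$.
\item Suppose $v\in N$, that $B\in N$ is a safe subtree of $T^v$, and
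that $W\in N$ is a witness for $B$. If $(y_0,\dots,y_{m-1})$ has the
same length as $x$ and runs through $W$, then $N$ accepts $x\cat y_j$
for some $j<m$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose first that $x$ is empty. Then (1) is trivial. For (2), if $y_0$
ran through a null $Z\in N$, then $B\cap Z$ would be a safe subtree of
$Z$.

Now let $x$ have type $w$. By Proposition \ref{badprop}, some
$x\restr\gamma$ with $\gamma<\delta_N$ lies outside
$\bad(w,x\restr\alpha_p,p,D)$. Since $x\restr\gamma\in N$, clause (1)
follows by elementarity.

If (2) fails, then each $x\cat y_j$ runs through a null set $Y_j\in N$.
Put
\[
Z=\{(x',y_0',\dots,y'_{m-1})\in T^w\otimes W:
x'\cat y'_j\in Y_j\text{ for all }j<m\}.
\]
Then $Z\in N$, and $(x,y_0,\dots,y_{m-1})$ runs through $Z$, so $Z$ is a
subtree. The tuple $x$ runs through the projection of $Z$ to $T^w$, so
this projection is not null. But $Z^{(j)}\subs Y_j$ is null for every
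$j$, which is impossible because $W$ is a witness.
\end{proof}

\begin{lem}\label{limitlem}
Let $\langle p_n:n<\omega\rangle$ be decreasing, and let
$\delta=\sup_n\alpha_{p_n}$ exceed every $\alpha_{p_n}$. Let $u$ be a
countable set of points of length $\delta$ such that
\begin{itemize}
\item[(a)] each point of $u$ is carried by all but finitely many $p_n$;
\item[(b)] for each $(v,B)\in\bigcup_n\Phi_{p_n}$, the level $B_\delta$
contains infinitely many pairwise disjoint injective tuples whose points
lie in $u$.
\end{itemize}
Then the sequence has the lower bound
\[
\Bigl(\delta,\ \{(\xi,t)\in u:t\in T^\xi\},\ \bigcup_n a_{p_n},\
\bigcup_n\Phi_{p_n}\Bigr).
\]
\end{lem}
\begin{proof}
Two distinct points of $u$ restrict to distinct points of $u_{p_n}$ for
large $n$. A point of $u$ also restricts to a point of $u_{p_n}$ for
large $n$, while a point of $\bigcup_n a_{p_n}$ lies in $a_{p_n}$ for
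large $n$. With openness, this gives clause (3) of Definition
\ref{conddef}. Clause (4) is (b). Clause (6) relative to $p_n$ follows
from (a) and the fact that $p_k\le p_n$ for $k\ge n$.
\end{proof}

To iterate, we must build generic sequences without knowing what the
trees look like on level $\delta_N$. So we prepare for countably many
possibilities at once.

\begin{defn}
A \emph{continuation} for a model $N$ is a function $\ell$ that assigns
to each pruned tree $W\in N$ a nonempty countable set $\ell(W)$ of
sequences of length $\delta_N$ running through $W$, subject to the
following rule. If $B,W\in N$ are pruned, $W\subs B^m$, and
$(y_0,\dots,y_{m-1})\in\ell(W)$, then each $y_j$ lies in $\ell(B)$. The
\emph{true} continuation is $W\mapsto W_{\delta_N}$.
\end{defn}

\begin{lem}\label{fusion}
Let $\mathcal L$ be a countable set of continuations for $N$. Suppose
$N$ accepts a tuple $x$ of length $\delta_N$, and $p\in N$ carries $x$.
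Then there are an $(N,P(\X))$--generic sequence
$\langle p_n:n<\omega\rangle$ with $p_0=p$, and a countable set $u$ of
points of length $\delta_N$ that includes the points of $x$, such that
\begin{itemize}
\item[(a)] each point of $u$ is carried by all but finitely many $p_n$;
\item[(b)] for each $\ell\in\mathcal L$ and each
$(v,B)\in\bigcup_n\Phi_{p_n}$, the set $\ell(B)$ contains infinitely
many pairwise disjoint injective tuples whose points lie in $u$.
\end{itemize}
\end{lem}
\begin{proof}
List the dense open sets in $N$ as $\langle D_n:n<\omega\rangle$. We
construct $p_n\in N$ and tuples $x^n$, accepted by $N$ and carried by
$p_n$, starting from $p$ and $x$. At step $n$ a bookkeeping device
selects $\ell\in\mathcal L$ and $(v,B)\in\Phi_{p_n}$, in such a way that
every pair in (b) is selected infinitely often. If there is nothing to
select, put $x^{n+1}=x^n$.

Otherwise, choose $s\in B_{\alpha_{p_n}}$ that is carried by $p_n$ and
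disjoint from $x^n\restr\alpha_{p_n}$. Let $W\in N$ be a pruned witness
for $B[s]$, and take $(y_0,\dots,y_{m-1})\in\ell(W)$. Each $y_j$ extends
$s$ and belongs to $\ell(B)$. By Lemma \ref{acceptlem}(2), we can choose
$j$ so that $N$ accepts $x^{n+1}=x^n\cat y_j$. By the choice of $s$, the
condition $p_n$ carries $x^{n+1}$.

In either case, Lemma \ref{acceptlem}(1) gives $p_{n+1}\le p_n$ in
$N\cap D_n$ that carries $x^{n+1}$. Finally, let $u$ be the set of all
points of the $x^n$.
\end{proof}

By Proposition \ref{cliqueprop}, the ordinals $\alpha_{p_n}$ are cofinal
in $\delta_N$. So if $\mathcal L$ contains the true continuation, Lemma
\ref{limitlem} gives a lower bound.

\begin{thm}\label{picthm}
$P(\X)$ is totally proper and has the $\aleph_2$--p.i.c.
\end{thm}
\begin{proof}
Total properness is the preceding remark, applied with $x$ empty.

Let $N_i$, $N_j$, $h$ and $p$ be as in Definition \ref{forcingdef}(2),
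and let $\delta=\delta_{N_i}=\delta_{N_j}$. The map $h$ fixes $\X$ and
all hereditarily countable members of $N_i$. In particular, a tree
$W\in N_i$ agrees with $h(W)$ below level $\delta$, so
$W\mapsto h(W)_\delta$ is a continuation for $N_i$. Apply Lemma
\ref{fusion} to this continuation and the true one, with $x$ empty.

Lemma \ref{limitlem}, applied to $u$, gives a lower bound $q$ for the
$p_n$. Applied to $\{(h(\xi),t):(\xi,t)\in u\}$, it gives a lower bound
$q'$ for the $h(p_n)$. Any index in $d_q\cap d_{q'}$ lies in
$N_i\cap N_j$ and is therefore fixed by $h$. So $u_q$ and $u_{q'}$ have
the same points with that index, and so do $a_q$ and $a_{q'}$. Hence
\[
(\delta,\ u_q\cup u_{q'},\ a_q\cup a_{q'},\ \Phi_q\cup\Phi_{q'})
\]
is a common extension of $q$ and $q'$. It forces that $\dot G\cap N_i$
is generated by the $p_n$ and that $\dot G\cap N_j$ is generated by the
$h(p_n)$, as required.
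\end{proof}

\begin{thm}\label{completethm}
If $P$ is totally proper and forces that $\dot\X$ is gentle, then
$P(\dot\X)$ is complete for $P$.
\end{thm}
\begin{proof}
Let $N_0$, $N_1$, $\bar G$ and $\dot q$ be as in Definition
\ref{forcingdef}(4). Suppose the generic filter $G$ contains a lower
bound of $\bar G$, and let $\pi_G:N_0[G]\to M$ be the transitive
collapse. The set $M$ is the extension of the collapse of $N_0$ by the
image of $\bar G$. So $M$ lies in $V$ and does not depend on $G$, and
neither does $\pi_G(\dot z^G)$ for a name $\dot z\in N_0$.

The map $\pi_G$ sends each tree to its part below level $\delta_{N_0}$.
We may therefore transfer continuations for $N_0[G]$ to $M$, and
whether a function on $M$ is a continuation does not depend on $G$. In
the same way, the conclusion of Lemma \ref{fusion} depends only on $M$
and on the collapsed objects.

Let $\mathcal L$ be the set of continuations on $M$ that belong to
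$N_1$. In one extension $V[G]$ as above, apply Lemma \ref{fusion} to
$N_0[G]$, $\mathcal L$, $\dot q^G$ and the empty tuple. The collapsed
sequence $\langle\pi_G(p_n):n<\omega\rangle$ and the set
$\bar u=\{(\pi_G(\xi),t):(\xi,t)\in u\}$ are hereditarily countable, so
they lie in $V$. In $V$, choose names $\dot q_n\in N_0$ whose collapsed
values are the $\pi_G(p_n)$, with $\dot q_0=\dot q$.

Now let $G$ be any generic filter containing an $(N_1,P)$--generic lower
bound of $\bar G$. The true continuation for $N_0[G]$, transferred to
$M$, belongs to $N_1[G]$. It is hereditarily countable, so it lies in
$N_1[G]\cap V=N_1$, and hence in $\mathcal L$. Thus Lemma \ref{limitlem}
applies to the generic sequence $\langle\dot q_n^G:n<\omega\rangle$ and
the set $\{(\pi_G^{-1}(\xi),t):(\xi,t)\in\bar u\}$, and it gives a lower
bound.
\end{proof}

A tuple accepted by one model of a tower need not be accepted by the
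earlier ones. For this reason we aim only for weak $<\omega_1$--properness.
What makes the proof work is that Lemma \ref{acceptlem}(2) offers
finitely many choices.

\begin{thm}\label{weakthm}
$P(\X)$ is weakly $<\omega_1$--proper.
\end{thm}
\begin{proof}
Fix a tower $\langle N_i:i\le\alpha\rangle$, and write $\delta_i$ for
$\delta_{N_i}$. Say $q$ is \emph{good at $i$} if for every dense open
$D\in N_i$ there is an $r\in D\cap N_i$ with $q\le r$. This property
passes to extensions of $q$. It holds at a limit $i$ if it holds at
cofinally many smaller indices.

\begin{claim}\label{towerclaim}
Let $I\subs\alpha+1$ have order type $\omega^\rho$, and put
$\beta=\sup I$. Let $x$ be empty or a node of length $\delta_\beta$ in
some $T^w$. Suppose $N_i$ accepts $x$ for all $i\in I$, and
$p\in N_{\min I}$ carries $x$. Then there is a $q\le p$ with
$\alpha_q=\delta_\beta$ that carries $x$, is good at $\beta$, and is
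good on a subset of $[\min I,\beta]$ of order type $\omega^\rho$. If
$\beta<\alpha$, such a $q$ exists in $N_{\beta+1}$.
\end{claim}
\begin{proof}[Proof of Claim]
The last sentence follows from the rest by elementarity, since the
parameters of the conclusion lie in $N_{\beta+1}$. We use induction on
$\rho$. If $\rho=0$, then $I=\{\beta\}$, and Lemmas \ref{fusion} and
\ref{limitlem} apply.

Let $\rho>0$, and choose $\rho_n<\rho$ with
$\sum_n\omega^{\rho_n}=\omega^\rho$. Call a subset of $I$ \emph{large}
if it has order type $\omega^\rho$. Large sets are cofinal in $\beta$,
and their nonempty final segments are large. If a large set is split
into finitely many pieces, then one piece is large.

We construct conditions $p_n\in N_\beta$, tuples $x^n$ of length
$\delta_\beta$ carried by $p_n$, and large sets $I_n$ such that $N_i$
accepts $x^n$ for all $i\in I_n$. We start from $p$, $x$ and $I$. At
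step $n$ the bookkeeping selects $(v,B)\in\Phi_{p_n}$, so that each
promise that ever appears is selected infinitely often. As in Lemma
\ref{fusion}, choose $s\in B_{\alpha_{p_n}}$ carried by $p_n$ and
disjoint from $x^n\restr\alpha_{p_n}$, and a pruned witness
$W\in N_\beta$ for $B[s]$. Take
$(y_0,\dots,y_{m-1})\in W_{\delta_\beta}$.

Pass to a final segment of $I_n$ whose models contain $p_n$ and $W$, and
whose minimum exceeds the $n$th term of a fixed sequence cofinal in
$\beta$. For each remaining $i$, Lemma \ref{acceptlem}(2) gives a $j<m$
such that $N_i$ accepts $x^n\cat y_j$. A single $j$ works on a large set
$I_{n+1}$, and we put $x^{n+1}=x^n\cat y_j$. If $\Phi_{p_n}$ is empty,
we only pass to the final segment and keep $x^n$.

Let $J_n$ be the initial segment of $I_{n+1}$ of order type
$\omega^{\rho_n}$, and let $\beta_n=\sup J_n<\beta$. Apply the induction
hypothesis to $J_n$, $x^{n+1}\restr\delta_{\beta_n}$ and $p_n$. This
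gives $p_{n+1}\in N_{\beta_n+1}$.

By Lemma \ref{limitlem}, the points of the $x^n$ yield a lower bound $q$
that has $\alpha_q=\delta_\beta$ and carries $x$. We have
$\beta_n<\min J_{n+1}$, because
$\delta_{\beta_n}=\alpha_{p_{n+1}}\in N_{\min J_{n+1}}$. The condition
$q$ is good on a subset of $[\min J_n,\beta_n]$ of order type
$\omega^{\rho_n}$ for each $n$. The union of these sets has order type
$\omega^\rho$ and is cofinal in $\beta$, so $q$ is good at $\beta$ as
well.
\end{proof}

Write $\alpha=\omega^{\rho_1}+\dots+\omega^{\rho_r}$, with partial sums
$0=\gamma_0<\dots<\gamma_r=\alpha$. Given $p\in N_0$, apply the claim
repeatedly with $x$ empty. Use $I=\{0\}$ first. Then, for
$k=1,\dots,r$, use $I=\{\gamma_k\}$ if $\rho_k=0$, and the open interval
$I=(\gamma_{k-1},\gamma_k)$ otherwise. The final condition is good at
$0$, and it is good on a subset of each $(\gamma_{k-1},\gamma_k]$ that
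has the order type of that interval. So it is good on a set of order
type $\alpha+1$.
\end{proof}

\begin{conc}\label{conc1}
If $\X$ is gentle, then $P(\X)$ satisfies the hypotheses placed on the
iterands in Facts \ref{nnr} and \ref{pic}, and it adds an uncountable
clique to every graph in $\X$.
\end{conc}
\begin{proof}
The first part is Theorems \ref{picthm}--\ref{weakthm}. If $G$ is
generic, then $\{t:(\xi,t)\in a_p\text{ for some }p\in G\}$ is an
$E^\xi$--clique. It is uncountable by Proposition \ref{cliqueprop},
since $\omega_1$ is preserved.
\end{proof}

\section{Handling Dangerous Products}

We need two sources of gentle families. The first is the analogue for
graphs of the maximal safe families of \cite{ENS}.

\begin{defn}
A family of graphs is \emph{safe} if all of its finite products $T^v$
are safe. A graph $(S,F)$ is \emph{dangerous} if some finite power
$(S,F)^m$ has a free subtree.
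\end{defn}

In a safe family only countable sets are null, so every subtree is a
witness for itself. Thus safe families are gentle. A family is safe as
soon as its finite subfamilies are, so maximal safe families exist by
Zorn's Lemma.

\begin{thm}\label{maxthm}
Let $\X$ be a maximal safe family, and let $(S,F)$ be any graph in the
ground model. After forcing with $P(\X)$, either $(S,F)$ has an
uncountable clique or it is dangerous.
\end{thm}
\begin{proof}
If $(S,F)$ is in $\X$, it acquires an uncountable clique. So assume that
it is not in $\X$, and that it is not already dangerous. By maximality
there are a type $v$, an $m\ge1$, and a free subtree $Z$ of
$(T^v,E^v)\otimes(S,F)^m$.

Let $Y$ be the projection of $Z$ to $T^v$, and give it the relation
$E^v$. Any finite product of copies of $Y$ and members of $\X$ is a
subtree of a finite product of members of $\X$, and is therefore safe.
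By maximality, $Y$ belongs to $\X$.

So in the extension $Y$ has an uncountable clique $A$. For $x\in A$,
choose $s_x\in S^m$ with $(x,s_x)\in Z$. Since $Z$ is free and $A$ is a
clique, the $s_x$ are pairwise unrelated. Their lengths are unbounded,
so their downward closure is a free subtree of $(S,F)^m$.
\end{proof}

The second alternative looks like a failure, but it is the one we will
use. If the \emph{opposite} color is dangerous on a safe tree, then that
tree has a witness.

Let $\X$ be a family of graphs. Suppose that for each $\xi$ we are given
an open relation $F^\xi$ on $T^\xi$, disjoint from $E^\xi$, such that
$E^\xi\cup F^\xi$ is dense. For $x,y\in T^v$, put
\[
x\,F_v\,y\iff x_i\,F^{v(i)}\,y_i\text{ for \emph{some} }i<|v|.
\]
Then $F_v$ is an open relation on $T^v$, and it is disjoint from $E^v$.

\begin{thm}\label{witthm}
Let $B\subs T^v$ be a safe subtree. Every free subtree $W$ of
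$(B,F_v)^m$ is a witness for $B$.
\end{thm}
\begin{proof}
Let $Z\subs T^w\otimes W$ be a subtree whose projection to $T^w$ is not
null, and suppose that every $Z^{(j)}$ is null. We shrink $Z$ several
times.

First replace $Z$ by the preimage of a safe subtree of its projection to
$T^w$. Next consider $j=0,\dots,m-1$ in turn. The current $Z^{(j)}$ is a
null subtree, so it is not safe, and it has a free subtree. Replace $Z$
by the preimage of that subtree. Finally, prune $Z$. Now the projection
of $Z$ to $T^w$ is safe, and every $Z^{(j)}$ is free for $E^{w\cat v}$.

By safety, $Z$ contains nodes
\[
z=(x,y_0,\dots,y_{m-1})\quad\text{and}\quad
z'=(x',y'_0,\dots,y'_{m-1})
\]
with $x\,E^w\,x'$. Apply Lemma \ref{denselem}(2) once for each $j<m$ and
$i<|v|$, extending $z$ and $z'$ within $Z$. In this way we arrange that
the $i$th entries of $y_j$ and $y'_j$ are related by
$E^{v(i)}\cup F^{v(i)}$. By openness, we still have $x\,E^w\,x'$.

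Fix $j<m$. Since $Z^{(j)}$ is free and $x\,E^w\,x'$, the tuples $y_j$
and $y_j'$ are not $E^v$--related. So in some coordinate $i$ they are
related by $F^{v(i)}$, which means that $y_j\,F_v\,y'_j$. This holds for
every $j<m$, contradicting the freeness of $W$.
\end{proof}

\begin{conc}\label{conc2}
Let $\X$ and the $F^\xi$ be as above, with every $(T^\xi,E^\xi)$ safe.
Suppose every $E^v$--safe subtree $B$ of every $T^v$ has a subtree $B'$
for which $(B',F_v)$ is dangerous. Then $\X$ is gentle.
\end{conc}

\section{The Iteration}

Let $V$ be any model of CH. We define a countable support iteration
$\langle P_\alpha,\dot Q_\alpha:\alpha<\omega_2\rangle$ in which
$Q_\alpha=P(\X_\alpha)$. The family $\X_\alpha\in V[G_\alpha]$ is chosen
as follows.
\begin{itemize}
\item If $\alpha$ is zero or a successor, then $\X_\alpha$ is a maximal
safe family.
\item If $\alpha$ is a limit, then $\X_\alpha$ lists all safe graphs
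$(T,E)$ for which there is an open relation $F$ on $T$ such that $F$ is
disjoint from $E$, the union $E\cup F$ is dense, and
$T,E,F\in V[G_\beta]$ for some $\beta<\alpha$. Safety and density are
computed in $V[G_\alpha]$.
\end{itemize}
Each stage treats all of its candidates together, so no bookkeeping is
required and the size of $2^{\aleph_1}$ plays no role.

We must check that the families at limit stages are gentle. New subtrees
do appear at such stages, but they contain old ones. The proof is a
variant of the standard argument that limit stages add no branches to
$\omega_1$--trees.

\begin{lem}\label{oldsub}
Let $\alpha$ be a limit ordinal, and suppose $P_\beta$ is totally proper
and has proper iterands for all $\beta\le\alpha$. Let $T$ be a tree in
$V[G_{\beta_0}]$, where $\beta_0<\alpha$. Then every subtree of $T$ in
$V[G_\alpha]$ contains a subtree that lies in $V[G_\beta]$ for some
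$\beta<\alpha$.
\end{lem}
\begin{proof}
Suppose $p$ forces that $\dot U$ is a counterexample, where $\dot T$ is
a $P_{\beta_0}$--name. Let $N$ be a model containing these objects, and
put $\delta=\delta_N$. Choose $\beta_0<\beta_1<\cdots$ in $N\cap\alpha$,
cofinal in $N\cap\alpha$. Let $\langle\dot t_n:n<\omega\rangle$ be
$P_{\beta_0}$--names that enumerate $\dot T_\delta$.

We build $(N,P_{\beta_n})$--generic conditions $q_n$, with
$q_0\le p\restr\beta_0$ and $q_{n+1}\restr\beta_n=q_n$, together with
$P_{\beta_n}$--names $\dot p_n$. Put $p_{-1}=p$. The condition $q_n$ is
to force that
\begin{enumerate}
\item $\dot p_n\in N\cap P_\alpha$, $\dot p_n\le\dot p_{n-1}$, and
$\dot p_n\restr\beta_n\in\dot G_{\beta_n}$;
\item $\dot p_n$ forces some proper initial segment of $t_n$ to lie
outside $\dot U$.
\end{enumerate}

To define $\dot p_n$, work in $V[G_{\beta_n}]$ with $q_n\in G_{\beta_n}$
and $p_{n-1}\restr\beta_n\in G_{\beta_n}$. Let $U'$ be the set of
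$s\in T$ such that no $r\le p_{n-1}$ with
$r\restr\beta_n\in G_{\beta_n}$ forces $s\notin\dot U$. This set is
closed under initial segments. It is contained in $U$ in any further
extension whose generic filter contains $p_{n-1}$, so it is countable by
the choice of $p$. Since $U'\in N[G_{\beta_n}]$, there is a
$\gamma<\delta$ with $t_n\restr\gamma\notin U'$. By elementarity, a
condition $r$ showing this exists in $N[G_{\beta_n}]\cap V=N$. Let $p_n$
be such an $r$.

The properness extension lemma \cite[Section 2]{Ab} now gives an
$(N,P_{\beta_{n+1}})$--generic $q_{n+1}$ that satisfies
$q_{n+1}\restr\beta_n=q_n$ and forces
$\dot p_n\restr\beta_{n+1}\in\dot G_{\beta_{n+1}}$. As in the limit case
of the proof of that lemma, $\bigcup_nq_n$ forces every $\dot p_n$ into
$\dot G_\alpha$. It therefore forces that $p\in\dot G_\alpha$ and that
$\dot U$ has no node on level $\delta$, which is absurd.
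\end{proof}

\begin{claim}\label{gentleclaim}
$P_\alpha$ is totally proper for $\alpha\le\omega_2$, and $\X_\alpha$ is
forced to be gentle for $\alpha<\omega_2$.
\end{claim}
\begin{proof}
We use induction on $\alpha$. Total properness follows from the
induction hypothesis, Conclusion \ref{conc1} and Fact \ref{nnr}. Safe
families are gentle, so it remains to consider $\X_\alpha$ for a limit
$\alpha<\omega_2$.

Work in $V[G_\alpha]$. For each graph $(T^\xi,E^\xi)$ in $\X_\alpha$,
fix a relation $F^\xi$ as in the definition of that family. Let
$B\subs T^v$ be a safe subtree. The tree $T^v$ and the relation $F_v$
appear before stage $\alpha$. By Lemma \ref{oldsub}, $B$ has a subtree
$B'$ such that the graph $(B',F_v)$ lies in $V[G_\beta]$ for some
successor $\beta<\alpha$.

By Theorem \ref{maxthm}, in $V[G_{\beta+1}]$ this graph either has an
uncountable clique or is dangerous. An uncountable $F_v$--clique would
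be a set of pairwise $E^v$--unrelated nodes of $B$, which is impossible
because $B$ is safe in $V[G_\alpha]$. So $(B',F_v)$ is dangerous, and it
remains so in $V[G_\alpha]$. Conclusion \ref{conc2} now applies.
\end{proof}

We can now prove our main result.

\begin{thm}\label{MAIN}
The model $V[G_{\omega_2}]$ has the same reals, the same cardinals and
the same value of $2^{\aleph_1}$ as $V$. It satisfies CH and $(\star)$.
Consequently, in this model
\begin{enumerate}
\item every Aronszajn tree satisfies CAT;
\item any two Aronszajn lines have uncountable suborders that are
isomorphic or anti-isomorphic;
\item every Aronszajn line contains a Countryman line.
\end{enumerate}
\end{thm}
\begin{proof}
By Claim \ref{gentleclaim}, no reals are added and $\omega_1$ is
preserved, so CH holds. By Theorem \ref{picthm} and Fact \ref{pic},
$P_{\omega_2}$ has the $\aleph_2$--c.c. Hence all cardinals are
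preserved, and every graph in the final model appears at an intermediate
stage.

Let $\theta=(2^{\aleph_1})^V$, so that $\theta^{\aleph_1}=\theta$. Each
iterand has size at most the current value of $2^{\aleph_1}$. Counting
names shows by induction that each $P_\alpha$ has a dense subset of size
at most $\theta$ and forces $2^{\aleph_1}=\theta$.

To prove $(\star)$, let $T$, $E$ and $E'$ be given in $V[G_{\omega_2}]$.
If $T$ has an $E$--free subtree $Z$, then $(Z,E')$ is safe by density.
In that case replace $T$ by $Z$ and interchange $E$ with $E'$. So we may
assume that $(T,E)$ is safe. Choose $\beta$ with $T,E,E'\in V[G_\beta]$,
and a limit $\alpha$ with $\beta<\alpha<\omega_2$. Safety and density
are statements about all subtrees, so they hold in $V[G_\alpha]$. Thus
$(T,E)$ belongs to $\X_\alpha$, and $Q_\alpha$ adds an uncountable
$E$--clique.

For (1), let $K\subs T$. Let $E$ relate the incomparable nodes whose
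meet is in $K$, and let $E'$ relate the other incomparable nodes. These
relations are open, and their union is dense by Lemma \ref{denselem}(1).
An uncountable clique for either one is the antichain we need.

For (2), we use the standard tree of cuts of a line.

\begin{claim}
Let $L=\{l_\alpha:\alpha<\omega_1\}$ be an Aronszajn line, enumerated
without repetition. Define $t_\alpha:\alpha\to2$ by
$t_\alpha(\gamma)=1\Leftrightarrow l_\gamma<l_\alpha$. Then the initial
segments of the $t_\alpha$ form an Aronszajn tree $T(L)$. If $t_\alpha$
and $t_\beta$ are incomparable, then $l_\alpha<l_\beta$ if and only if
$t_\alpha<_{\mathrm{lex}}t_\beta$.
\end{claim}
\begin{proof}[Proof of Claim]
If $t_\alpha(\gamma)=0$ and $t_\beta(\gamma)=1$, then
$l_\alpha<l_\gamma<l_\beta$. This proves the last sentence.

If a level were uncountable, then uncountably many points of $L$ would
be separated from one another by a countable set. Those points would
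embed into $\mathbb R$.

Suppose $b:\omega_1\to2$ is a branch. Recursively choose $\alpha_\nu$,
for $\nu<\omega_1$, so that $t_{\alpha_\nu}$ is defined and agrees with
$b$ at all earlier $\alpha_\mu$. The points $l_{\alpha_\nu}$ with
$b(\alpha_\nu)=1$ increase, and the others decrease. So $L$ contains
$\omega_1$ or $\omega_1^*$, a contradiction.
\end{proof}

Let $L$ and $L'$ be Aronszajn lines, which we may assume have size
$\aleph_1$. Consider the pairs of nodes $(s,t),(s',t')$ of
$T(L)\otimes T(L')$ that are incomparable in both coordinates. Put such
a pair into $E$ if the lexicographic orders in the two coordinates
agree, and into $E'$ otherwise. These are disjoint open relations. Their
union is dense: given two subtrees, prune them and apply Lemma
\ref{denselem} once in each coordinate.

Let $A$ be an uncountable clique for $E$ or for $E'$. For each
$(s,t)\in A$, choose a point of $L$ whose sequence extends $s$ and a
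point of $L'$ whose sequence extends $t$. By the claim, the chosen pairs
form a strictly increasing or strictly decreasing map between
uncountable subsets of $L$ and $L'$.

For (3), apply (2) with $L'$ a Countryman line, which exists by
\cite{Sh76}. Uncountable suborders of a Countryman line are Countryman,
and so are their reverses.
\end{proof}

\begin{cor}
If ZFC is consistent, then so is the theory ZFC $+$ CH $+$ CAT $+$
``every Aronszajn line contains a Countryman line''. One may add either
$2^{\aleph_1}=\aleph_2$ or $2^{\aleph_1}>\aleph_2$.
\end{cor}

Cliques are antichains, so there are no Suslin trees in our model. This
is unavoidable, since a Countryman line has no uncountable suborder in
common with a Suslin line. Krueger and Martinez Mendoza also ask for
versions of their problems in which a Suslin tree survives. The
following is one such version, and our construction does not settle it.

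\begin{problem}
Is it consistent with CH that there is a Suslin tree, while every
Aronszajn line contains a Countryman line or a Suslin line?
\end{problem}

A natural approach is to restrict the families $\X_\alpha$ to graphs
that remain safe after forcing with a fixed Suslin tree. One would then
have to show that the witnesses of Theorem \ref{witthm} can still be
found.

\end{document}
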